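\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}_g}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}_{\rm WP}^g}
\newcommand{\Prob}{\mathbb{P}_{\rm WP}^g}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ni}{N^{\rm iso}}
\newcommand{\Nn}{N^{\rm ni}}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
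\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\begin{document}

\title{The slope of the moduli space of curves for large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s_g$ be the infimum of the slopes of effective divisors on the moduli space $\Mbar$ of stable curves of genus $g$. We show that there are universal constants $C,c>0$ for which the following hold:
\begin{enumerate}
\item $s_g\le C/\log\log g$. Thus $s_g\to0$, and the slopes of effective divisors have no positive lower bound independent of the genus.
\item $s_g\ge c/(\log g)^2$.
\end{enumerate}
The first bound comes from holomorphic Morse inequalities, applied to a sum over the short simple closed geodesics of a Weil-Petersson random surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $g\ge3$, the rational Picard group of $\Mbar$ is generated by the Hodge class $\lambda$ and the boundary classes $\delta_0,\dots,\delta_{[g/2]}$. An effective divisor $D\equiv a\lambda-\sum b_i\delta_i$ with all $b_i>0$ has \emph{slope} $s(D)=a/\min_i b_i$. The slope of $\Mbar$ is
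\[ s_g:=\inf_D s(D). \]
This number governs much of the birational geometry of $\Mbar$. For instance, Harris-Mumford \cite{HMu82} and Eisenbud-Harris \cite{EH87} proved that $\Mbar$ is of general type for $g\ge24$ by finding divisors of small slope.

Harris-Morrison \cite{HMo90} conjectured that $s_g\ge6+\frac{12}{g+1}$. Counterexamples were given by Farkas-Popa \cite{FP05}, and in infinitely many genera by Farkas \cite{Far09}. To our knowledge, every effective divisor found so far has slope greater than $6$. In the other direction, the known lower bounds have order $1/g$; see \cite{HMo90,Che10} and the bound $s_g\ge\frac{60}{g+4}$ of Pandharipande \cite{Pan12}. It has remained open whether $s_g$ stays above $6$, or above any positive constant. The latter statement is often called the weak slope conjecture, and we refer to the survey \cite{CFM13} for a discussion. For principally polarized abelian varieties the corresponding slope tends to zero, by the dimension count of Tai \cite{Tai82}.

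We approach this problem through random hyperbolic surfaces. Hou-Wu \cite{HW26} recently studied the total mass of the Brownian loop measure as a random variable on $\cM_g$. They write it as a sum over closed geodesics and integrate it by Mirzakhani's formula. For large genus only the simple non-separating geodesics matter, because geodesics that fill a subsurface cost a power of $g$.

This random variable has a logarithmic pole along the boundary $\delta=\sum\delta_i$. We use a sum over short simple closed geodesics with a pole of the same kind to define a Hermitian metric on $\mathcal O(\delta)$, and treat the \emph{curvature} of the resulting metric as the random variable. A similar decomposition of the geodesics then shows that the curvature has the right sign on all but a negligible part of $\cM_g$. This gives our first result.

\begin{theorem}\label{thm-upper}
There is a universal constant $C>0$ such that for every $g\ge3$,
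\[ s_g\le\frac{C}{\log\log g}. \]
In particular, $\lim\limits_{g\to\infty}s_g=0$.
\end{theorem}

\begin{rem*}
The following picture motivates the proof but is not used in it. Put $\kappa_1=12\lambda-\delta$. Since $\ell^2/2$ is the moment map for twisting along a geodesic of length $\ell$, passing from $\kappa_1$ to $\kappa_1-t\delta$ resembles removing from $\cM_g$ the surfaces of systole less than $2\pi\sqrt t$. By Mirzakhani-Petri \cite{MP19}, a positive proportion of $\cM_g$ survives for every fixed $t$ as $g\to\infty$. Slope $6$ corresponds to systole $2\pi$, where this proportion is already extremely small.
\end{rem*}

Our second result shows that $s_g$ decays more slowly than any power of $g$.

\begin{theorem}\label{thm-lower}
There is a universal constant $c>0$ such that for every $g\ge3$,
\[ s_g\ge\frac{c}{(\log g)^2}. \]
\end{theorem}

The two bounds do not match. The picture above suggests that $(\log g)^{-2}$ is the true order, but we do not prove this. Also, the divisors in Theorem \ref{thm-upper} are obtained by an existence argument and are not explicit.

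\subsection*{Notations}
The letters $C,c$ denote positive universal constants, which may change from line to line. We write $f_1\prec f_2$ for $f_1\le Cf_2$, and $f_1\asymp f_2$ if $f_1\prec f_2\prec f_1$. Constants that depend on the genus are indicated, as in $O_g(1)$. Probability and expectation for the normalized Weil-Petersson measure on $\cM_g$ are $\Prob$ and $\E$. The set of unoriented simple closed geodesics of length at most $L$ on $X$ is $\cS_L(X)$.

\subsection*{Plan of the paper}
Section \ref{sec-pre} collects the background, defines the truncated mass, and gives the form of the Morse inequalities that we need. Theorem \ref{thm-lower} is proved in Section \ref{sec-lower}. In Section \ref{sec-levi} we estimate the Levi form of the truncated mass at an arbitrary surface. In Section \ref{sec-upper} we average these estimates over $\cM_g$ and prove Theorem \ref{thm-upper}.

\section{Preliminary}\label{sec-pre}

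\subsection{Collars and counting geodesics}\label{ss-collar}
The facts in this subsection may be found in \cite[Chapter 4 and Lemma 6.6.4]{Bus92}. A simple closed geodesic $\gamma$ has an embedded collar of half-width $w_\gamma$, where $\sinh w_\gamma\sinh(\ell_\gamma/2)=1$. Disjoint simple closed geodesics have disjoint collars.

Fix a universal $\ell_0\in(0,1)$ such that $w_\gamma>3$ whenever $\ell_\gamma\le\ell_0$. We call a primitive closed geodesic \emph{thin} if its length is at most $\ell_0$. Thin geodesics are simple and mutually disjoint. In the collar of a thin geodesic $\beta$, at distance $\rho$ from $\beta$, the injectivity radius is $\asymp\ell_\beta\cosh\rho$. Outside these collars it is at least $c$.

A simple closed geodesic $\gamma\ne\beta$ that enters the collar of $\beta$ must cross $\beta$. In that case $\ell_\gamma\ge2w_\beta$, and therefore
\begin{equation}\label{eq-cross}
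1/\ell_\beta\prec e^{\ell_\gamma/2}.
\end{equation}
Finally, for all $X\in\cM_g$ and $L>0$,
\begin{equation}\label{eq-count}
\#\cS_L(X)\prec ge^L.
\end{equation}

\subsection{The Brownian loop measure and the boundary divisor}
We regard $\Mbar$ as an orbifold. Near a stable curve with $k$ nodes it has local coordinates that include the plumbing parameters $z_1,\dots,z_k$, and $\delta$ is given by $z_1\cdots z_k=0$. The length $\ell_j$ of the geodesic pinched at the $j$-th node satisfies
\begin{equation}\label{eq-plumb}
\frac{4\pi^2}{\ell_j}=-\log|z_j|^2+O_g(1),
\end{equation}
and the lengths of all other simple closed geodesics are locally bounded below; see \cite{Wol90}.

By Wang-Xue \cite{WX25} and Lemonde-Wang \cite{LW26}, the Brownian loops with killing rate $\kappa\geq 0$ that are homotopic to a nonzero power of a primitive closed geodesic of length $\ell$ have mass
\[ 2\sum_{m\ge1}\frac1m\cdot\frac{e^{(1/2-\sqrt{1/4+\kappa})m\ell}}{e^{m\ell}-1}\sim\frac{\pi^2}{3\ell}\qquad(\ell\to0). \]
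By \eqref{eq-plumb}, this is $-\frac1{12}\log|z_j|^2$ to leading order. The function $\Psi$ below has the same pole, multiplied by $12t$, and is cut off at a large length $L$. Brownian motion will play no further role.

Fix a smooth non-increasing function $\chi$ on $[0,\infty)$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. For $t,L>0$, put $p(x)=4\pi^2t\,\chi(x/L)$ and define the \emph{truncated mass}
\begin{equation}\label{eq-Psi}
\Psi(X)=\sum_{\gamma\in\cS_L(X)}\int_{\ell_\gamma(X)}^\infty\frac{p(x)}{x^2}\,dx.
\end{equation}
This is a locally finite sum of smooth functions on Teichm\"uller space, so $\Psi$ is smooth on $\cM_g$. For $\ell_\gamma\le L/2$ the summand is $4\pi^2t/\ell_\gamma$ plus a constant. Hence \eqref{eq-count} and \eqref{eq-plumb} give, near the boundary,
\begin{equation}\label{eq-pole}
\Psi=-t\log|z_1\cdots z_k|^2+O_{g,t,L}(1).
\end{equation}

\subsection{The Weil-Petersson metric}
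A bounded Beltrami differential $\nu$ on $X$ defines a holomorphic disc $s\mapsto X_{s\nu}$ in Teichm\"uller space. For a smooth real function $f$ we write
\[ \partial f(\nu)=\partial_sf(X_{s\nu})\big|_{s=0},\qquad \Lev f(\nu)=\partial_s\partial_{\bar s}f(X_{s\nu})\big|_{s=0}. \]
We identify Hermitian forms with real $(1,1)$-forms, so that $\Lev f$ corresponds to $\frac{i}{2\pi}\partial\bar\partial f$.

The squared Weil-Petersson norm of a tangent vector is $\|\nu\|^2=\int_X|\nu|^2dA$, where $\nu$ is its harmonic representative. Any other representative has larger $L^2$-norm. If $(\nu_j)$ is an orthonormal basis of harmonic Beltrami differentials, then
\begin{equation}\label{eq-Bergman}
\sum_j|\nu_j(z)|^2=\sup_{\|\nu\|=1}|\nu(z)|^2\prec\frac1{\min\{1,\inj(z)\}}.
\end{equation}
Indeed, apply the mean value inequality on a disc of radius $1$ in the universal cover. This disc maps to $X$ with multiplicity $\prec1/\min\{1,\inj(z)\}$.

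The class $\kappa_1=12\lambda-\delta$ is ample \cite{CH88}. We describe a Hermitian metric on a line bundle by local weights $\phi$, so that a section $\sigma$ has squared norm $|\sigma|^2e^{-\phi}$.

\begin{theorem}[Wolpert \cite{Wol83,Wol85,Wol90}]\label{thm-Wolpert}
The $\Q$-line bundle $\kappa_1$ has a continuous Hermitian metric on $\Mbar$ that is smooth on $\cM_g$, and whose curvature $\omega=\Lev\phi$ on $\cM_g$ is given by $\omega(\nu)=c_0\|\nu\|^2$. Here $c_0>0$ is a universal constant.
\end{theorem}

Eigenvalues, traces and determinants of Hermitian forms on $\cM_g$ will always be taken relative to $\omega$.

\subsection{Bounds on Weil-Petersson volumes}
Let $V_{g,n}(x_1,\dots,x_n)$ be the volume of the moduli space of genus $g$ surfaces with geodesic boundaries of lengths $x_i$. Write $V_{g,n}$ for its value at $0$, and $V_g=V_{g,0}$. A \emph{multicurve} is a set of disjoint, pairwise non-isotopic, essential simple closed curves.

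\begin{theorem}[Mirzakhani {\cite[Theorem 7.1]{Mir07}}]\label{thm-Mirz}
Let $\Gamma$ be an ordered multicurve with $k$ components on a closed surface of genus $g\geq 3$. For every measurable $F\ge0$,
\[ \E\Big[\sum_{\alpha\in\mathrm{Mod}_g\cdot\Gamma}F(\ell_{\alpha_1},\dots,\ell_{\alpha_k})\Big]\le\frac1{V_g}\int_{\R_+^k}F(x)V(\Gamma,x)\,x_1\cdots x_k\,dx. \]
Here $V(\Gamma,x)$ is the product of the volumes $V_{g_i,n_i}(\cdot)$ of the complementary components, with boundary lengths prescribed by $x$.
\end{theorem}

We use two of the volume bounds on which \cite{HW26} is based. The first is \cite[Lemma 3.2]{Mir13}:
\begin{equation}\label{eq-vol1}
V_{g,n}(x_1,\dots,x_n)\le e^{(x_1+\cdots+x_n)/2}V_{g,n}.
\end{equation}
The second is due to Nie-Wu-Xue \cite[Lemma 24]{NWX23}. For all $q\ge1$ and $n_1,\dots,n_q\ge0$,
\begin{equation}\label{eq-vol2}
\sum_{g_1,\dots,g_q}V_{g_1,n_1}\cdots V_{g_q,n_q}\le C\Big(\frac Cg\Big)^{q-1}V_g,
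\end{equation}
where the numbers $2g_i-2+n_i$ are required to be positive with sum $2g-2$.

\subsection{Holomorphic Morse inequalities}
For a real $(1,1)$-form $\theta$ on a complex manifold $U$, let $U(\theta,\le1)$ be the set where $\theta$ is non-degenerate and has at most one negative eigenvalue. Demailly \cite{Dem85} proved that if $\theta$ is the curvature of a smooth Hermitian line bundle $B$ on a compact complex manifold $Y$ of dimension $n$, then
\begin{equation}\label{eq-Dem}
h^0(Y,mB)\ge\frac{m^n}{n!}\int_{Y(\theta,\le1)}\theta^n-o(m^n).
\end{equation}
Our metrics are not smooth along the boundary, so we need the following variant.

\begin{proposition}\label{prop-Morse}
Let $Y$ be a smooth projective variety of dimension $n$, and let $U$ be the complement of a divisor. Let $A_1,A_2$ be ample $\Q$-line bundles on $Y$. Suppose that $A_i|_U$ has a smooth metric with curvature $\theta_i\ge0$, whose weights are locally bounded on $Y$. Put $\theta=\theta_1-\theta_2$. If $\int_{U(\theta,\le1)}\theta^n>0$, then $A_1-A_2$ is big.
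\end{proposition}

\begin{proof}
Write $\theta_i=\alpha_i+\Lev\varphi_i$ on $U$, where $\alpha_i$ is a K\"ahler form in $c_1(A_i)$ and $\varphi_i$ is bounded. Then $\varphi_i$ extends to a bounded $\alpha_i$-plurisubharmonic function on $Y$. The Monge-Amp\`ere measure of a bounded potential does not charge divisors \cite{BT82}, so
\begin{equation}\label{eq-mass}
\int_U(\theta_1+\theta_2)^n=(A_1+A_2)^n.
\end{equation}

Let $\tau$ be a small positive multiple of the logarithm of a smooth norm of the section defining $Y\setminus U$. It is $\alpha_i$-plurisubharmonic for $i=1,2$. Let $R=2+\max_i\sup|\varphi_i|$ and set
\[ \varphi_{i,\eta}=\widetilde{\max}\big\{(1-\eta)\varphi_i+\eta\tau,\,-R\big\},\qquad0<\eta<1. \]
Here $\widetilde{\max}$ is a regularized maximum, equal to the maximum when its arguments differ by at least $1$. The function $\varphi_{i,\eta}$ is constant near $Y\setminus U$. Thus $\theta_{i,\eta}=\alpha_i+\Lev\varphi_{i,\eta}$ is smooth and semipositive on $Y$. It tends to $\theta_i$ uniformly on compact subsets of $U$ as $\eta\to0$.

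Put $\theta_\eta=\theta_{1,\eta}-\theta_{2,\eta}$. We have $|\theta_\eta^n|\le(\theta_{1,\eta}+\theta_{2,\eta})^n$ pointwise, and the right side has total mass $(A_1+A_2)^n$. By \eqref{eq-mass}, for each compact $K\subset U$,
\[ \limsup_{\eta\to0}\int_{Y\setminus K}|\theta_\eta^n|\le\int_{U\setminus K}(\theta_1+\theta_2)^n. \]
This is arbitrarily small when $K$ is large. On $K$, the integrand in \eqref{eq-Dem} depends continuously on the form, since it vanishes wherever the signature changes. Hence $\int_{Y(\theta_\eta,\le1)}\theta_\eta^n\to\int_{U(\theta,\le1)}\theta^n$. Now apply \eqref{eq-Dem} to $\theta_\eta$ for small $\eta$.
\end{proof}

\section{The lower bound for the slope}\label{sec-lower}

In this section we bound the order to which a section of a multiple of $\kappa_1$ can vanish along the boundary.

\begin{theorem}\label{thm-t-lower}
If $t>0$ is rational and a positive multiple of $\kappa_1-t\delta$ is effective, then $t\prec(\log g)^2$.
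\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-lower}, assuming Theorem \ref{thm-t-lower}]
Let $D\equiv a\lambda-\sum b_i\delta_i$ be effective with all $b_i>0$. Intersecting with a power of an ample class shows that $a>0$. We may assume that $s(D)<12$, and we put $t=12/s(D)-1$. Then
\[ \kappa_1-t\delta\equiv\frac{12}aD+\sum_i\Big(\frac{12b_i}a-1-t\Big)\delta_i \]
is an effective $\Q$-divisor. So $s(D)=12/(1+t)\ge c/(\log g)^2$.
\end{proof}

The proof of Theorem \ref{thm-t-lower} is modelled on the classical proof that Siegel cusp forms of small slope vanish, in which one examines a point where the invariant norm is largest; see e.g. \cite{PY00}. Reduction theory is replaced by the existence of a wide collar, an idea used by Buser-Sarnak \cite{BS94} to study period matrices.

\begin{lemma}\label{lem-annulus}
Every $X\in\cM_g$ contains an embedded essential annulus of modulus at least $c/\log g$.
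\end{lemma}

\begin{proof}
Let $\gamma$ be a shortest closed geodesic. It is simple, and its length $\ell$ is at most $2\log(4g-2)$ by comparison of areas. An arc that joins two distinct lifts of $\gamma$ projects to an arc which closes up to an essential loop after adding a subarc of $\gamma$ of length at most $\ell/2$. So such an arc has length at least $\ell/2$. Hence $\gamma$ has an embedded open collar of half-width $w=\max\{\ell/4,w_\gamma\}\ge c$. Its modulus is $2\arctan(\sinh w)/\ell$.
\end{proof}

\begin{lemma}\label{lem-disc}
Suppose that $X$ contains an embedded essential annulus of modulus $M$. Then there is a $1$-periodic holomorphic map $w\mapsto X(w)$ from the upper half-plane to $\cM_g$ with $X(iM)=X$ such that, writing $y=\im w$,
\[ \sys X(w)\le\pi/y,\qquad\|\partial_wX(w)\|^2\prec y^{-3}. \]
\end{lemma}

\begin{proof}
Identify the annulus with $\{0<\im\zeta<M\}/\Z$. Let $X(w)$ be obtained by pulling back the complex structure on it under $\zeta\mapsto\re\zeta+\frac wM\im\zeta$. The Beltrami coefficient $\frac{iM-w}{iM+w}$ is holomorphic in $w$, and replacing $w$ by $w+1$ performs a Dehn twist. The surface $X(w)$ contains the annulus $\{0<\im\zeta<y\}/\Z$. The Schwarz lemma then gives the bound on the systole. It also shows that the middle third of this annulus has hyperbolic area $\prec1/y$ in $X(w)$.

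The surface $X(w+s)$ can be obtained from $X(w)$ through the map $\zeta\mapsto\zeta+s\,b(\im\zeta)$, where $b$ is $0$ on the lower third, $1$ on the upper third, and linear in between. So $\partial_wX(w)$ has a representative that is supported on the middle third and has absolute value $\frac3{2y}$ there. This gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-t-lower}]
Let $\sigma\ne0$ be a section of $m\kappa_1$ that vanishes to order at least $mt$ along $\delta$. Put $v=\frac1m\log\|\sigma\|^2$, using the metric of Theorem \ref{thm-Wolpert}. Then $\Lev v\ge-\omega$ in the sense of currents on $\cM_g$. By \eqref{eq-plumb} and the compactness of $\Mbar$,
\begin{equation}\label{eq-v}
v(X)\le-\frac{4\pi^2t}{\sys X}+O_{g,\sigma}(1).
\end{equation}
So $v$ attains its maximum $v_0$ at some $X\in\cM_g$. Apply Lemmas \ref{lem-annulus} and \ref{lem-disc} to this $X$, with $M\ge c/\log g$.

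Since $\partial_w\partial_{\bar w}(1/y)=1/(2y^3)$, there is a universal $C_0$ such that
\[ h(w)=v(X(w))+\frac{C_0}y+4\pi ty \]
is subharmonic. It is $1$-periodic, and by \eqref{eq-v} it is bounded above on $\{y\ge M/2\}$. We apply the maximum principle in the coordinate $e^{2\pi iw}$, in which the puncture is removable, and obtain
\[ v_0+\frac{C_0}M+4\pi tM=h(iM)\le\sup_{y=M/2}h\le v_0+\frac{2C_0}M+2\pi tM. \]
Therefore $t\le C_0/(2\pi M^2)\prec(\log g)^2$.
\end{proof}

\section{The Levi form of the truncated mass}\label{sec-levi}

Call $\gamma\in\cS_L(X)$ \emph{isolated} if each lift of $\gamma$ to the universal cover is at distance greater than $2$ from every other lift of every member of $\cS_L(X)$. Let $\Ni(X)$ and $\Nn(X)$ be the numbers of isolated and non-isolated members of $\cS_L(X)$. The goal of this section is the following deterministic estimate.

\begin{theorem}\label{thm-levi}
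There are universal constants $\eps,L_0,C_1>0$ with the following property. Let $L\ge L_0$ and $t=\eps L^2$, let $\Psi$ be given by \eqref{eq-Psi}, and put $\theta=\omega-\Lev\Psi$.
\begin{enumerate}
\item There is $R=R(g,L)$ such that $\theta\ge-R\omega$ on $\cM_g$.
\item If $\Nn(X)=0$, then $\theta$ is positive definite at $X$, and $\det\theta\ge2^{-\Ni(X)}$.
\item If $\theta$ has exactly one negative eigenvalue at $X$, then
\[ |\det\theta|\le\exp\big(C_1L^2\Ni(X)+e^L\Nn(X)\big). \]
\end{enumerate}
\end{theorem}

\subsection{Estimates for a single geodesic}
Let $\gamma$ be a simple closed geodesic of length $\ell$. The annular cover of $X$ associated to $\gamma$ is
\[ A=\{\zeta=x+iy:\ 0<y<\pi\}/\ell\Z, \]
with hyperbolic metric $|d\zeta|/\sin y$. The signed distance $r$ to the core geodesic satisfies $\sin y=\sech r$ and $dy=\sech r\,dr$. We lift Beltrami differentials to $A$ and regard them as functions of $\zeta$.

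Let $\|\cdot\|_A$ be the norm of $L^2(A,dx\,dy)$. Let $\cH$ be the closed span of the functions $\overline{e^{2\pi in\zeta/\ell}}$ with $n\ne0$, and let $P$ be the orthogonal projection onto $\cH$.

The Hessian of a length function has been computed by Wolpert \cite{Wol08} and Axelsson-Schumacher \cite{AS12}. We derive it in a form that displays the cancellation occurring as $\ell\to0$. The first formula below is Gardiner's.

\begin{lemma}\label{lem-var}
For every bounded Beltrami differential $\nu$ on $X$,
\[ \partial\ell_\gamma(\nu)=\frac1\pi\int_A\nu\,dx\,dy,\qquad\Lev\Big(-\frac1{\ell_\gamma}\Big)(\nu)=\frac2{\pi\ell^2}\|P\nu\|_A^2. \]
\end{lemma}

\begin{proof}
Write $\ell(s)=\ell_\gamma(X_{s\nu})$. With the complex structure $s\nu$, the annulus $A$ has modulus $\pi/\ell(s)$. The modulus is the least Dirichlet energy of a real multivalued function with period $1$. Hence
\[ \frac{\pi\ell^2}{\ell(s)}=\min_{h=x+v}\ 4\int_A\frac{|h_{\bar\zeta}-s\nu h_\zeta|^2}{1-|s\nu|^2}\,dx\,dy, \]
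where $v$ runs over real single-valued functions of finite energy.

Put $\nabla v=v_x+iv_y$, and let $\langle\cdot,\cdot\rangle$ be the real inner product of $L^2(A,dx\,dy)$. The minimizer has $\|\nabla v\|_A=O(|s|)$. For such $v$ the energy equals
\[ \pi\ell-2\re\Big(s\int_A\nu\,dx\,dy\Big)+2|s|^2\|\nu\|_A^2+\|\nabla v\|_A^2-4\langle s\nu,\nabla v\rangle+O(|s|^3). \]
Let $\Pi$ be the real orthogonal projection onto the space $\cE$ of gradients. The minimum of the two terms involving $v$ is $-4\|\Pi(s\nu)\|_A^2$. The linear term in $s$ gives the first formula, and the quadratic terms give
\begin{equation}\label{eq-second}
\pi\ell^2\Lev(1/\ell_\gamma)(\nu)=2\|\nu\|_A^2-2\|\Pi\nu\|_A^2-2\|\Pi(i\nu)\|_A^2.
\end{equation}

Let $\cE_0$ be the closure of the gradients of compactly supported real functions. The orthogonal complement of $\cE_0\oplus i\cE_0$ consists of the antiholomorphic functions. Among these, the gradients of single-valued functions form $\R i\oplus\cH$. So we have orthogonal decompositions
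\[ L^2=\cE_0\oplus i\cE_0\oplus\R\oplus\R i\oplus\cH,\qquad\cE=\cE_0\oplus\R i\oplus\cH. \]
It follows that $\|\Pi\nu\|_A^2+\|\Pi(i\nu)\|_A^2=\|\nu\|_A^2+\|P\nu\|_A^2$. Inserting this in \eqref{eq-second} gives the second formula.
\end{proof}

In particular, $-1/\ell_\gamma$ is plurisubharmonic. The next lemma bounds the trace of its Levi form independently of the dimension of $\cM_g$.

\begin{lemma}\label{lem-trace}
We have $\tr\Lev(-1/\ell_\gamma)\prec e^{\ell/2}$. If $\gamma$ crosses no thin geodesic, then $\tr\Lev(-1/\ell_\gamma)\prec1$.
\end{lemma}

\begin{proof}
Fix a smooth function $\chi_0\colon\R\to[0,1]$ that vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Let $\rho_\beta$ be the distance to $\beta$, and define on $X$
\[ W=1+\sum_{\beta\text{ thin}}\frac{\chi_0(w_\beta-\rho_\beta)}{\ell_\beta\cosh\rho_\beta}. \]
Then $W\asymp1/\min\{1,\inj\}$ and $|\nabla W|\prec W$. In a collar, the hyperbolic Laplacian $\Delta=\operatorname{div}\operatorname{grad}$ satisfies $\Delta\sech\rho=-\sech^3\rho<0$. Where the cutoff is not constant we have $\ell_\beta\cosh\rho_\beta\asymp1$. Hence $\Delta W\le C$ on $X$.

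Lift $W$ to $A$, and let $m(r)\ge1$ be its mean over the circle at signed distance $r$ from the core. Then $(m'\cosh r)'\le C\cosh r$ and $|m'|\prec m$. For $r\ge r_0\ge0$ this gives $m'(r)\le Cm(r_0)$, and so $m(r)\prec m(r_0)(1+r-r_0)$. The same argument applies on the other side of the core. By \eqref{eq-Bergman},
\begin{equation}\label{eq-tail}
\begin{split}
\sum_j\int_{|r|\ge r_0}|\nu_j|^2\,dx\,dy&\prec\ell\int_{|r|\ge r_0}m(r)\sech r\,dr\\
&\prec\ell e^{-r_0}\big(m(r_0)+m(-r_0)\big).
\end{split}
\end{equation}
By Lemma \ref{lem-var}, the trace is a universal multiple of $\ell^{-2}\sum_j\|P\nu_j\|_A^2$.

Suppose first that $\ell>\ell_0$. Taking $r_0=0$ in \eqref{eq-tail}, we find that the trace is $\prec\sup_\gamma W$. This supremum is $1$ if $\gamma$ crosses no thin geodesic. In general it is $\prec e^{\ell/2}$ by \eqref{eq-cross}.

Suppose now that $\ell\le\ell_0$. A harmonic differential has the form
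\[ \nu=\sin^2y\,\sum_{n\in\Z}\overline{a_ne^{2\pi in\zeta/\ell}}. \]
The term $n=0$ is killed by $P$, so
\[ \|P\nu\|_A^2\le\ell\sum_{n\ne0}|a_n|^2\int_0^\pi\sin^4y\;e^{-4\pi ny/\ell}\,dy. \]
For $n>0$ the last integral is $\prec(\ell/n)^5$, and the part with $y\le\ell/(4\pi n)$ is already $\asymp(\ell/n)^5$. For $n<0$, by symmetry, a fixed proportion of the integral comes from $\pi-y\le\ell/(4\pi|n|)$. The Fourier modes are orthogonal on each horizontal circle. Therefore
\[ \|P\nu\|_A^2\prec\int_{\sin y\le\ell}|\nu|^2\,dx\,dy. \]
Apply \eqref{eq-tail} with $\cosh r_0=1/\ell$. The circles $r=\pm r_0$ lie in the collar of $\gamma$, and $W\le2$ on them. We obtain $\sum_j\|P\nu_j\|_A^2\prec\ell^2$, as required.
\end{proof}

\begin{lemma}\label{lem-grad}
For every harmonic $\nu$ and every simple closed geodesic $\gamma$, we have $|\partial\ell_\gamma(\nu)|^2/\ell_\gamma\prec e^{\ell_\gamma/2}\|\nu\|^2$. Moreover,
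\[ \sum_{\gamma\in\cS_L(X)\text{ isolated}}\frac{|\partial\ell_\gamma(\nu)|^2}{\ell_\gamma}\prec\|\nu\|^2. \]
\end{lemma}

\begin{proof}
Lemma \ref{lem-var} and the Cauchy-Schwarz inequality give
\[ \frac{|\partial\ell_\gamma(\nu)|^2}{\ell_\gamma}\le\frac1\pi\|\nu\|_A^2=\frac1\pi\int_X|\nu(z)|^2\sum_{\tilde\gamma}\sech^2d(\tilde z,\tilde\gamma)\,dA(z), \]
where $\tilde z$ is a lift of $z$ and $\tilde\gamma$ runs over the lifts of $\gamma$ to the hyperbolic plane.

Consider any family of geodesics in the plane with disjoint $w$-neighborhoods, where $w\le1$. Each neighborhood contains a set of area at least $cw$ within distance $2$ of the point of the geodesic nearest to $\tilde z$. The function $e^{-2d(\tilde z,\cdot)}$ is integrable on the plane. So the sum of $\sech^2d(\tilde z,\cdot)$ over the family is $\prec1/w$.

For the lifts of one geodesic $\gamma$, take $w=\min\{1,w_\gamma\}\ge ce^{-\ell_\gamma/2}$. For the lifts of all the isolated geodesics together, take $w=1$.
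\end{proof}

\subsection{Proof of Theorem \ref{thm-levi}}

\begin{proof}
As a function of $-1/\ell_\gamma$, the summand of $-\Psi$ has derivative $p(\ell_\gamma)$. The chain rule therefore gives $\theta=\omega+H-Q$, where
\[ H=\sum_{\gamma\in\cS_L}p(\ell_\gamma)\Lev\Big(-\frac1{\ell_\gamma}\Big),\qquad Q=\sum_{\gamma\in\cS_L}\frac{|p'(\ell_\gamma)|}{\ell_\gamma}\cdot\frac{|\partial\ell_\gamma|^2}{\ell_\gamma}. \]
Both forms are semipositive, and $Q$ has rank at most $\Ni+\Nn$.

Since $p'$ is supported in $[L/2,L]$, we have $|p'(x)|/x\prec t/L^2=\eps$. By Lemma \ref{lem-grad} we may fix a universal $\eps\in(0,1)$ such that
\begin{equation}\label{eq-Q}
Q\le\Big(\frac12+Ce^{L/2}\Nn\Big)\omega.
\end{equation}
Together with \eqref{eq-count}, this proves (1). If $\Nn=0$, then $\theta\ge\omega-Q$, where $Q\le\frac12\omega$ has rank at most $\Ni$. This proves (2).

An isolated geodesic crosses no thin geodesic. So Lemma \ref{lem-trace} gives
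\[ \tr H\prec L^2\big(\Ni+e^{L/2}\Nn\big). \]
Suppose that $\theta$ has exactly one negative eigenvalue. By \eqref{eq-Q}, its absolute value is at most $Ce^{L/2}\Nn$. Since $\theta\le\omega+H$, the min-max principle bounds the product of the other eigenvalues by $\det(\omega+H)\le e^{\tr H}$. This proves (3) once $L_0$ is large enough.
\end{proof}

\section{The upper bound for the slope}\label{sec-upper}

We now show that the Morse integral of $\theta$ is positive. This yields the following result.

\begin{theorem}\label{thm-big}
There is a universal $c_1>0$ such that for all sufficiently large $g$, the class $\kappa_1-t\delta$ with $t=\lfloor c_1\log\log g\rfloor$ is big on $\Mbar$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-upper}, assuming Theorem \ref{thm-big}]
For large $g$, some multiple of $12\lambda-(1+t)\delta$ is effective. Removing boundary components from such a divisor can only lower its slope. So $s_g\le12/(1+t)$. The finitely many remaining genera are covered by the bound $s_g\le12$, which holds because $\kappa_1$ is ample.
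\end{proof}

For $T\ge1$, let $D_T(X)$ be the largest number of pairwise disjoint members of $\cS_T(X)$. A \emph{$T$-piece} is a component, of Euler characteristic $-1$, of the complement of a set of disjoint members of $\cS_T(X)$. These are essentially the tangles of Monk-Thomas \cite{MT22}. Let $J_T(X)$ be the largest number of pairwise disjoint $T$-pieces.

\begin{lemma}\label{lem-tangle}
If $L$ exceeds a universal constant, then $\Ni\le D_L$ and $\Nn\le e^{15L}J_{6L}$.
\end{lemma}

\begin{proof}
Isolated geodesics are disjoint, which gives the first bound. To each non-isolated $\gamma$ we attach an embedded connected graph $G_\gamma\supset\gamma$, as follows.

If $\gamma$ crosses some $\gamma'\in\cS_L$, add to $\gamma$ a subarc of $\gamma'$ between two consecutive intersections. Otherwise, take a shortest arc from a lift of $\gamma$ to another lift of a member $\gamma'$ of $\cS_L$, possibly with $\gamma'=\gamma$. It has length at most $2$. By minimality, its projection is simple and has interior disjoint from $\gamma\cup\gamma'$. Add this projection and $\gamma'$ to $\gamma$.

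In both cases $G_\gamma$ has length at most $3L$ and Euler characteristic $-1$. The image of $\pi_1(G_\gamma)$ in $\pi_1(X)$ contains elements with distinct axes. It is therefore free of rank two, and $\pi_1(G_\gamma)$ injects. So a regular neighborhood of $G_\gamma$ is isotopic to a $6L$-piece, and disjoint graphs give disjoint pieces.

Choose a maximal disjoint family $G_{\gamma_1},\dots,G_{\gamma_j}$, so that $j\le J_{6L}$, and choose points $z_i\in\gamma_i$. A non-isolated thin geodesic is crossed by a member of $\cS_L$. Thus \eqref{eq-cross} gives $\inj(z_i)\ge ce^{-L/2}$, whether or not $\gamma_i$ is thin.

Every $G_\gamma$ meets some $G_{\gamma_i}$. So $\gamma$ is freely homotopic to a loop of length at most $13L$ based at $z_i$. By comparing areas in the universal cover, the number of homotopy classes of such loops is $\prec e^{13L}/\min\{1,\inj(z_i)\}^2\prec e^{14L}$. This gives the second bound.
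\end{proof}

\subsection{Two upper bounds}
The determinant in Theorem \ref{thm-levi} can be exponentially large in the number of short geodesics. So we need tail bounds for $D_T$ and $J_T$ over their whole range. As in \cite{HW26}, each extra complementary component costs a factor of $g$.

\begin{proposition}\label{prop-tail}
There is a universal $C_2\ge1$ such that for all $T\ge1$ and integers $k\ge1$,
\begin{equation}\label{eq-D}
\Prob(D_T\ge k)\le(C_2e^{2T})^kk^{-k/3}.
\end{equation}
Moreover, if $g$ is sufficiently large and $1\le T\le\log\log g$, then for all integers $j\ge1$,
\begin{equation}\label{eq-J}
\Prob(J_T\ge j)\le g^{-j/30}.
\end{equation}
\end{proposition}

We begin with a count of multicurves. Let $n(k,q)$ be the expected number of sets of $k$ disjoint members of $\cS_T$ whose complement has $q$ components. It vanishes unless $k\le3g-3$ and $q\le\min\{k+1,2g-2\}$.

\begin{lemma}\label{lem-multi}
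For $k,q\geq 1$, we have
\[ n(k,1)\le(Ce^{2T}/k)^k\qquad\text{and}\qquad n(k,q)\le(Ce^{2T})^kq^{k-q}g^{1-q}. \]
\end{lemma}

\begin{proof}
Order and orient the curves, and label the complementary components. This can be done in $2^kk!\,q!$ ways. The mapping class group orbit of the resulting object is determined by the labels on the $2k$ sides of the curves and by the genera of the components. There are at most $q^{2k}$ choices of labels. Each orbit maps at most $2^k$-to-one onto an orbit of ordered multicurves. Hence Theorem \ref{thm-Mirz}, \eqref{eq-vol1} and \eqref{eq-vol2} give
\[ n(k,q)\le\frac{q^{2k}}{k!\,q!}\Big(\int_0^Txe^x\,dx\Big)^k\cdot C\Big(\frac Cg\Big)^{q-1}. \]
The integral is at most $e^{2T}$. Both bounds now follow from $m!\ge(m/e)^m$ and $q\le2k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-tail}]
For \eqref{eq-D} we may assume that $3\le k\le3g-3$. Suppose that $k$ disjoint members of $\cS_T$ cut $X$ into $q$ components.

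If $q\le2k/3$, consider the curves outside a spanning tree of the dual graph. There are at least $k'=\lceil k/3\rceil$ of them, and their union does not separate $X$. So this case has probability at most $n(k',1)\le(Ce^{2T})^kk^{-k/3}$.

If $q>2k/3$, then $q\le2g$ and $g\ge k/3$ give
\[ q^{k-q}g^{1-q}\le C^kg^{1-k/3}\le C^kk^{-k/3}. \]
There are at most $k+1$ values of $q$, so \eqref{eq-D} follows from Lemma \ref{lem-multi}.

For \eqref{eq-J}, the boundary curves of $j$ disjoint $T$-pieces form a multicurve with $k$ components, where $j/2\le k\le3j$. If $j\le g^{1/4}$, the pieces do not exhaust $X$, so the number $q$ of complementary components satisfies $j+1\le q\le4j$. By Lemma \ref{lem-multi}, the probability is at most
\[ 12j^2(Ce^{2T})^{3j}(4j)^{2j}g^{-j}\le\big(Ce^{6T}g^{-1/2}\big)^j\le g^{-j/30}. \]
If $j>g^{1/4}$, apply \eqref{eq-D} with $k=\lceil j/2\rceil$. For large $g$ we have $C_2e^{2T}k^{-1/3}\le g^{-1/15}$. So the probability is at most $g^{-k/15}\le g^{-j/30}$.
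\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm-big}}

\begin{proof}
Let $t=\lfloor c_1\log\log g\rfloor$ and $L=\sqrt{t/\eps}$, where $c_1$ is chosen below. As $g\to\infty$ we have $L\to\infty$, while $6L\le\log\log g$ and $e^{16L}=o(\log g)$. Let $\theta$ be as in Theorem \ref{thm-levi}. For $i=0,1$, set
\[ \mathrm I_i=\E\Big[|\det\theta|\cdot\mathbf 1_{\{\theta\text{ has exactly $i$ negative eigenvalues}\}}\Big]. \]
We claim that $\mathrm I_0>\mathrm I_1$ for large $g$.

We first bound $\mathrm I_0$ from below. Let $k_0=\lceil(2C_2e^{2L})^3\rceil$, so that $k_0=o(\log g)$. By Lemma \ref{lem-tangle} and Proposition \ref{prop-tail},
\[ \Prob(\Ni\ge k_0)\le\tfrac12,\qquad\Prob(\Nn\ge1)\le g^{-1/30}\le\tfrac14. \]
Theorem \ref{thm-levi}(2) then gives
\begin{equation}\label{eq-I0}
\mathrm I_0\ge\tfrac14\cdot2^{-k_0}=g^{-o(1)}.
\end{equation}

Next we bound $\mathrm I_1$ from above. If $\theta$ has a negative eigenvalue, then $\Nn\ge1$, and so $J_{6L}\ge1$. By Theorem \ref{thm-levi}(3), Lemma \ref{lem-tangle} and the Cauchy-Schwarz inequality,
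\[ \mathrm I_1^2\le\E\Big[\exp(2C_1L^2D_L)\Big]\cdot\E\Big[\exp(2e^{16L}J_{6L})\mathbf 1_{\{J_{6L}\ge1\}}\Big]. \]
Put $B=C_2e^{2L+2C_1L^2}$. By \eqref{eq-D}, the first factor is at most $1+\sum_{k\ge1}B^kk^{-k/3}$. The terms with $k\ge8B^3$ are at most $2^{-k}$, and the others are at most $B^{8B^3}$. So the first factor is at most $\exp(B^4)$ for large $g$.

We now fix $c_1$ so small that $B^4\le\sqrt{\log g}$ for large $g$. The first factor is then $g^{o(1)}$. By \eqref{eq-J}, the second factor is at most
\[ \sum_{j\ge1}\big(\exp(2e^{16L})\,g^{-1/30}\big)^j=g^{-1/30+o(1)}. \]
Thus $\mathrm I_1\le g^{-1/60+o(1)}$. Together with \eqref{eq-I0}, this proves the claim.

By Looijenga \cite{Loo94}, there is a smooth projective variety $Y$ with a finite surjective morphism to $\Mbar$. Let $U\subset Y$ be the preimage of $\cM_g$. Choose an integer $R\geq 1$ so large that $\theta+R\omega\ge0$ and that $(R+1)\kappa_1-t\delta$ is ample. This is possible by Theorem \ref{thm-levi}(1) and the ampleness of $\kappa_1$.

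Let $A_1$ and $A_2$ be the pullbacks to $Y$ of $(R+1)\kappa_1-t\delta$ and $R\kappa_1$. Give them the local weights
\[ (R+1)\phi-\Psi-t\log|z_1\cdots z_k|^2\qquad\text{and}\qquad R\phi. \]
These are locally bounded by Theorem \ref{thm-Wolpert} and \eqref{eq-pole}. Their curvatures on $U$ are $\theta+R\omega$ and $R\omega$. Finally,
\[ \int_{U(\theta,\le1)}\theta^{3g-3}=(\mathrm I_0-\mathrm I_1)\int_U\omega^{3g-3}>0. \]
By Proposition \ref{prop-Morse}, the pullback of $\kappa_1-t\delta$ to $Y$ is big. Bigness descends under finite surjective morphisms, so $\kappa_1-t\delta$ is big on $\Mbar$.
\end{proof}

\end{document}
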